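\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Blow-up for critical fifth-order KdV]{Blow-up in the critical fifth-order KdV equation\\ for near-threshold negative energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fifth-order KdV equation $u_t-u_{xxxxx}+(u^9)_x=0$ is $L^2$-critical. We prove that every $H^2$ solution with negative energy and mass slightly above the ground state mass blows up in finite or infinite time, with a ground state as its blow-up profile. The blow-up time is finite if $\int_0^\infty x^\nu u_0^2<\infty$ for some $\nu>1$. The main step is a local virial estimate near the ground states, which change sign and are not explicit. The spectral property behind this estimate is proved without computer assistance, from the monotonicity of the Fourier transform of the ground state.
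\end{abstract}

\maketitle

\section{Introduction}

The fifth-order Korteweg--de Vries equation
$$
\partial_tu-\partial_x^5u+\partial_x(u^p)=0,\qquad x\in\R,
$$
is the case of the Kawahara equation \cite{Kaw} in which the third-order dispersion vanishes. With $p=2$ it arises, for instance, for capillary-gravity waves at the critical Bond number. Its scaling symmetry $u\mapsto\lambda^{4/(p-1)}u(\lambda x,\lambda^5t)$ preserves the $L^2$ norm when $p=9$. This power is the borderline for the stability of solitary waves, see Karpman \cite{Kar} and Levandosky \cite{Lev}. We study real-valued $H^2$ solutions of the critical equation
\begin{equation}\label{KdV5}
\partial_tu=\partial_x(u_{xxxx}-u^9).
\end{equation}
On their forward lifespan $[0,T)$ they conserve the mass $\|u\|_{L^2}^2$ and the energy
$$
E(u)=\frac12\int u_{xx}^2-\frac1{10}\int u^{10}.
$$

The equation has solitary waves $Q(x-t)$, where
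\begin{equation}\label{Qeq}
Q''''+Q=Q^9 .
\end{equation}
The \emph{ground states} are the solutions of \eqref{Qeq} that optimize the Gagliardo--Nirenberg inequality. They all have the same mass $M_*$, and the sharp inequality reads
\begin{equation}\label{GN}
E(f)\ge\frac12\Big(1-\frac{\|f\|_{L^2}^8}{M_*^4}\Big)\|f''\|_{L^2}^2 .
\end{equation}
Hence solutions of mass less than $M_*$ are global and bounded in $H^2$. The question is whether blow-up occurs just above $M_*$.

For the critical gKdV equation $u_t+(u_{xx}+u^5)_x=0$ the answer is known. Merle \cite{M} used the Liouville theorem of Martel \& Merle \cite{MM1} to prove that negative energy solutions of slightly supercritical mass blow up in finite or infinite time. Martel \& Merle identified the profile \cite{MM2} and obtained a finite blow-up time for data decaying on the right \cite{MM3}. Martel, Merle \& Rapha\"el \cite{MMR} found the rate. Kenig, Martel \& Robbiano \cite{KMR} treated fractional dispersion of order slightly below three by perturbation from gKdV. Martel \& Pilod \cite{MP} constructed a minimal mass blow-up solution of the modified Benjamin--Ono equation. For the 2D cubic Zakharov--Kuznetsov equation, negative energy blow-up is due to Farah, Holmer, Roudenko \& Yang \cite{FHRY}, and the finer dynamics to Chen, Lan \& Yuan \cite{CLY}. Both papers rely on numerically assisted spectral properties, see also \cite{HR}.

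In all these works the ground state is positive. The ground states of \eqref{Qeq} oscillate at infinity and have no explicit formula. In particular, the weight $-Q'/Q$, with which Martel \cite{Mar} obtained an exact virial identity for gKdV, is singular here. We know of no published blow-up criterion for \eqref{KdV5}. Our main result is the following.

\begin{theorem}[main theorem]\label{T:main}
There exists $\alpha_0>0$ with the following property. Let $u$ be the solution of \eqref{KdV5}, with maximal forward lifespan $[0,T)$, whose data $u_0\in H^2$ satisfy
\begin{equation}\label{hyp}
E(u_0)<0,\qquad \|u_0\|_{L^2}^2\le M_*+\alpha_0 .
\end{equation}
\begin{enumerate}
\item (blow-up and profile) We have
$$
\lim_{t\nearrow T}\|u_{xx}(t)\|_{L^2}=\infty,\qquad \int_0^T\|u_{xx}(t)\|_{L^2}^{-3/2}\,dt<\infty .
$$
There are a ground state $Q$ and parameters $\lambda(t)>0$, $x(t)\in\R$ such that $\lambda^{1/2}u(t,\lambda\,\cdot+x(t))\rightharpoonup Q$ in $H^2$ as $t\nearrow T$. If $T<\infty$, then $(T-t)^{2/5}\|u_{xx}(t)\|_{L^2}\to\infty$, so the blow-up is not self-similar.
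\item (finite time) If moreover $\int_0^\infty x^\nu u_0^2\,dx<\infty$ for some $\nu>1$, then $T<\infty$.
\end{enumerate}
\end{theorem}

Both parts apply to $u_0=\mu Q$ with $\mu>1$ close to $1$, and to all nearby data that decay on the right. Thus the solitary wave is unstable by finite time blow-up.

The theorem rests on two propositions. A solution satisfying \eqref{hyp} can be written as
\begin{equation}\label{decomp}
\lambda(t)^{1/2}u\big(t,\lambda(t)y+x(t)\big)=Q(y)+\epsilon(s,y),\qquad s=\int_0^t\lambda^{-5}\,dt',
\end{equation}
with $\epsilon$ small in $H^2$ and orthogonal to $Q^9$ and $Q'$ (Lemma \ref{L:geom}). The first proposition says that the remainder leaves the soliton region.

\begin{proposition}[local virial estimate]\label{P:virial}
There exist $\alpha_0>0$ and $A\ge100$ such that, under \eqref{hyp},
$$
\int_0^\infty\big\|\sech(y/A)\,\epsilon(s)\big\|_{H^2}^2\,ds<\infty .
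$$
\end{proposition}

The second proposition supplies the sign in this estimate. Let $V=9Q^8$, $\cL=\partial^4+1-V$, and
$$
\cB(f)=\int\big(5f''^2+f^2+2xVff'\big)\,dx-\frac{16}{M_*}\la f,xQ\ra\la f',Q^9\ra .
$$

\begin{proposition}[spectral property]\label{P:spec}
Let $Q$ be an even ground state. There is $c_0>0$ such that
$$
\cB(f)\ge c_0\|f\|_{H^2}^2\quad\text{for all }f\in H^2\text{ with }\la f,Q\ra=\la f,Q'\ra=0 .
$$
Moreover, $\ker\cL=\operatorname{span}\{Q'\}$.
\end{proposition}

\subsection{Outline}
Prop.~\ref{P:virial} is proved in \S\ref{S:virial} by a virial computation on the dual variable $v=(1+\delta\partial^4)^{-1}\cL\epsilon$. The passage to $\cL\epsilon$ is due to Martel \cite{Mar} and its regularization to Kenig \& Martel \cite{KM}. We impose orthogonality to $Q^p$ as in \cite{FHRY}, and as there it produces a rank two term in the virial form. To control the radiation, we couple this estimate with a second one at a larger scale, following Kowalczyk, Martel \& Mu\~noz \cite{KMM}.

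Part (1) of the theorem then follows from conservation of energy (\S\ref{S:part1}). For part (2) we use monotonicity of mass and an $L^1$-type functional, two tools from \cite{M,MM3} (\S\ref{S:part2}).

The main new ingredient is the proof of Prop.~\ref{P:spec} in \S\ref{S:spec}. By Lenzmann \& Sok \cite{LS}, $\hat Q$ is nonnegative and symmetric decreasing. Together with the first integral of \eqref{Qeq}, this gives explicit pointwise bounds on $Q$. On the Fourier side, the rank two term then reduces to an inequality valid for all decreasing functions. That inequality involves only rational functions and is checked in the Appendix.

\section{Notation}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of $L^2(\R)$. We set $\hat f(\xi)=\int fe^{-ix\xi}\,dx$ and $\Lambda f=\frac12f+yf'$. The local norms are
$$
\|f\|_\loc=\|\sigma f\|,\quad \sigma=\sech(y/10),\qquad
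\|f\|_A=\|\omega f\|_{H^2},\quad \omega=\sech(y/A),
$$
where $A\ge100$. Thus $\|f\|_\loc\le\|f\|_A$. Repeated integration by parts gives, for a smooth weight $\psi$,
\begin{equation}\label{kato}
2\int\psi f\,f^{(5)}=-5\int\psi'f''^2+5\int\psi'''f'^2-\int\psi^{(5)}f^2 .
\end{equation}

\section{Local theory and ground state properties}

We use the classical local theory given by the energy method \cite{Sau,ABFS}. Equation \eqref{KdV5} is locally well-posed in $H^2$, with continuous dependence and persistence of higher regularity. If $T<\infty$, then $\|u_{xx}(t)\|\to\infty$ as $t\nearrow T$. The differential inequalities below are derived for smooth solutions, with a cutoff at infinity where needed. Their integrated forms extend to $H^2$ solutions by continuous dependence.

Optimizers of the Gagliardo--Nirenberg inequality exist \cite[Appendix A]{BL}. Since the exponent $10$ is an even integer, the Fourier rearrangement theorem of \cite{LS} applies. It states that every optimizer is a constant multiple of a translate of a function whose Fourier transform is nonnegative, even and nonincreasing on $[0,\infty)$. Let $\cG$ be the set of ground states whose Fourier transform has these three properties.

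Each $Q\in\cG$ is even, and $Q$ and its derivatives are $O(e^{-|x|/2})$. Multiplying \eqref{Qeq} by $Q$ and by $\Lambda Q$, and differentiating its symmetries, we obtain
\begin{equation}\label{ids}
\|Q''\|^2=\tfrac14M_*,\quad \int Q^{10}=\tfrac54M_*,\quad
\cL Q=-8Q^9,\quad \cL Q'=0,\quad \cL\Lambda Q=-4Q .
\end{equation}
In particular $E(Q)=0$. By \eqref{GN}, $Q$ minimizes $E$ among functions of mass $M_*$. The second variation gives
\begin{equation}\label{Lpos}
\la\cL f,f\ra\ge0\quad\text{whenever }\la f,Q\ra=0 .
\end{equation}

\begin{lemma}[variational characterization]\label{L:var}
Suppose that $E(f_n)\le0$, $\|f_n''\|^2=\frac14M_*$ and $\limsup\|f_n\|^2\le M_*$. Then a subsequence converges in $H^2$, after translations, to an element of $\pm\cG$. Moreover, $\cG$ is finite.
\end{lemma}

\begin{proof}
Since $\int f_n^{10}\ge\frac54M_*$, the norms $\|f_n\|_{L^\infty}$ are bounded below. After translations, a subsequence therefore has a weak limit $f\ne0$. Let $r_n=f_n-f$. Then $\limsup\|r_n\|^2<M_*$, and the Brezis--Lieb lemma gives $E(f)+E(r_n)\le o(1)$. By \eqref{GN}, $\|r_n''\|\to0$, $E(f)=0$ and $\|f\|^2=M_*$. Thus the convergence is strong and $f$ is an optimizer. Its norms force it to solve \eqref{Qeq}.

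Applied to sequences in $\cG$, this shows that $\cG$ is compact, because evenness fixes the translations. By Prop.~\ref{P:spec}, whose proof is independent of this lemma, $\cL$ is invertible on even functions. Hence each point of $\cG$ is isolated.
\end{proof}

\section{Geometrical decomposition and the remainder equation}

\begin{lemma}[geometrical decomposition]\label{L:geom}
For every $\eta>0$ there is $\alpha_0>0$ such that the following holds under \eqref{hyp}, after replacing $u$ by $-u$ if necessary. There are $Q\in\cG$ and $C^1$ functions $\lambda(t)>0$, $x(t)$ on $[0,T)$ such that the remainder in \eqref{decomp} satisfies
$$
\la\epsilon,Q^9\ra=\la\epsilon,Q'\ra=0,\qquad \|\epsilon\|_{H^2}\le\eta .
$$
\end{lemma}

\begin{proof}
Rescale $u(t)$, preserving its mass, so that its second derivative has squared norm $\frac14M_*$. This gives a continuous curve in $H^2$. By Lemma \ref{L:var}, for small $\alpha_0$ the curve lies in a small neighborhood of the translates of $\pm\cG$. These translates form finitely many orbits at positive distance from each other, so the curve stays near one of them. The implicit function theorem now gives the orthogonality conditions, since $\la\Lambda Q,Q^9\ra=\frac12M_*$, $\la Q',Q'\ra>0$ and $\la\Lambda Q,Q'\ra=\la Q',Q^9\ra=0$.
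\end{proof}

From now on $\eta$ is small. In particular $\|u_{xx}\|\sim\lambda^{-2}$. Set $a=\lambda_s/\lambda$ and $b=x_s/\lambda-1$. Then
\begin{equation}\label{epeq}
\partial_s\epsilon=\partial_y\cL\epsilon+a\Lambda Q+bQ'+\mathcal R,\qquad
\mathcal R=a\Lambda\epsilon+b\epsilon_y-\partial_yN,
\end{equation}
where $N=(Q+\epsilon)^9-Q^9-V\epsilon$. Note that $|N|\lesssim\epsilon^2$ and $|N_y|\lesssim|\epsilon|(|\epsilon|+|\epsilon_y|)$. Pairing \eqref{epeq} with $Q^9$ and $Q'$ yields
\begin{equation}\label{param}
|a|+|b|\lesssim\|\epsilon\|_\loc,\qquad
a=\frac2{M_*}\la\cL\epsilon,(Q^9)'\ra+O(\|\epsilon\|_\loc^2).
\end{equation}

The variable $s$ ranges over all of $[0,\infty)$. Otherwise \eqref{param} would bound $\lambda$ from above and below. Then $T$ would be finite while $\|u_{xx}\|$ stays bounded, which is impossible.

\section{The local virial estimate, proof of Proposition \ref{P:virial}}\label{S:virial}

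In this section all constants are independent of $A$ and $\eta$.

\begin{lemma}[virial estimate for $\epsilon$]\label{L:v1}
Let $\varphi=A\tanh(y/A)$. There are $c_1,C_1>0$ such that, if $A$ is large and $A\eta$ is small,
$$
\frac d{ds}\int\varphi\epsilon^2\le-c_1\|\epsilon\|_A^2+C_1\|\epsilon\|_\loc^2 .
$$
\end{lemma}

\begin{proof}
We have $\varphi'=\omega^2$, $|\varphi|\le|y|$ and $|\varphi'''|+|\varphi^{(5)}|\lesssim A^{-2}\omega^2$. By \eqref{kato}, the term $\partial_y(\partial_y^4+1)\epsilon$ in \eqref{epeq} contributes
$$
-\int\omega^2(5\epsilon_{yy}^2+\epsilon^2)+O(A^{-2}\|\epsilon\|_A^2).
$$
For large $A$ this is at most $-2c_1\|\epsilon\|_A^2$, by interpolation.

Next, $V\epsilon+N$ is the sum of $\epsilon^9$ and multiples of $Q^{9-k}\epsilon^k$ with $1\le k\le8$. After an integration by parts, the latter contribute $O(\|\epsilon\|_\loc^2)$. The former contributes $\frac95\int\omega^2\epsilon^{10}\lesssim\eta\|\epsilon\|_A^2$. By \eqref{param}, the terms $a\Lambda Q+bQ'$ contribute $O(\|\epsilon\|_\loc^2)$. Finally, $a\Lambda\epsilon+b\epsilon_y$ contributes
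$$
-a\int y\omega^2\epsilon^2-b\int\omega^2\epsilon^2 .
$$
Since $\|y\omega\epsilon\|\lesssim A\eta$ and $|a|\lesssim\|\epsilon\|_A$, this is $O(A\eta\|\epsilon\|_A^2)$.
\end{proof}

For $0<\delta\le1$, let $\Theta=(1+\delta\partial^4)^{-1}$ and $v=\Theta\cL\epsilon$.

\begin{lemma}[weighted bounds]\label{L:weight}
Let $W=\cosh(\mu y)^{\pm1}$ with $0\le\mu\le\frac14$. Then
$$
\|W\partial^k\Theta f\|\lesssim\delta^{-k/4}\|Wf\|,\qquad 0\le k\le4 .
$$
\end{lemma}

\begin{proof}
The kernel $G$ of $(1+\partial^4)^{-1}$ satisfies $|G^{(k)}(y)|\lesssim e^{-|y|/\sqrt2}$ for $k\le3$. The kernel of $\Theta$ is $\delta^{-1/4}G(\delta^{-1/4}y)$, and $W(y)\le e^{|y-y'|/4}W(y')$. Schur's test proves the claim for $k\le3$. For $k=4$, use $\delta\partial^4\Theta=1-\Theta$.
\end{proof}

Consequently,
\begin{equation}\label{vbd}
\|\omega\Theta\cL f\|\lesssim_\delta\|\omega f\|,\qquad
\|v\|_A\lesssim_\delta\|\epsilon\|_A,\qquad \|v\|\lesssim_\delta\eta .
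\end{equation}

\begin{lemma}[conversion from $v$ to $\epsilon$]\label{L:conv}
We have $\|\epsilon\|_\loc\lesssim\|v\|_\loc$, uniformly in $\delta$.
\end{lemma}

\begin{proof}
Let $\|h/\sigma\|=1$, and let $h_1$ be the projection of $h$ orthogonal to $Q'$. Since $\ker\cL=\operatorname{span}\{Q'\}$, there is $k$ with $\cL k=h_1$ and $\|k\|_{H^4}\lesssim1$. Write $k=(1+\partial^4)^{-1}(h_1+Vk)$. Lemma \ref{L:weight} gives $\|k/\sigma\|+\|k''''/\sigma\|\lesssim1$. As $\epsilon\perp Q'$,
$$
|\la\epsilon,h\ra|=|\la\epsilon,\cL k\ra|=|\la v,k+\delta k''''\ra|\lesssim\|v\|_\loc .\qedhere
$$
\end{proof}

For $100\le B\le A$, set
$$
\psi=B\tanh(y/B)\,\omega^2,\qquad \zeta=\sech(y/B)\,\omega,\qquad z=\zeta v .
$$
Since $\zeta\ge e^{-|y|/50}$, we have $\|v\|_\loc+\|v_y\|_\loc\lesssim\|z\|_{H^1}$.

\begin{lemma}[virial estimate for $v$]\label{L:v2}
One can fix $\delta$, $B$ and $c_2,C_2>0$ so that, for all $A\ge B$,
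$$
\frac d{ds}\int\psi v^2\le-c_2\|z\|_{H^2}^2+C_2(A^{-1}+A\eta)\|\epsilon\|_A^2 .
$$
\end{lemma}

\begin{proof}
Apply $\Theta\cL$ to \eqref{epeq}, and use \eqref{ids} and $\cL\epsilon=\Theta^{-1}v$. We obtain
$$
\partial_sv=\cL v_y-\delta\Theta[V,\partial^4]v_y-4a\Theta Q+\Theta\cL\mathcal R .
$$
We pair each of the four terms with $2\psi v$. Put $\tau=B^{-1}+\delta^{1/4}$. The constants in front of $\tau$ below are independent of $\delta$ and $B$.

\emph{First term.} The weights satisfy
$$
\psi'=\zeta^2+O(BA^{-1}\omega^2),\qquad
|\psi'''|+|\psi^{(5)}|\lesssim B^{-2}\zeta^2+BA^{-1}\omega^2,
$$
$$
|\zeta'|+|\zeta''|\lesssim B^{-1}\zeta,\qquad
|\psi/\zeta^2-y|+|1/\zeta-1|\lesssim B^{-1}e^{|y|/10}.
$$
Hence \eqref{kato} gives
$$
2\la\psi v,\cL v_y\ra=-\int\big(5z''^2+z^2+2yVzz'\big)+O(\tau\|z\|_{H^2}^2)+O(BA^{-1}\|v\|_A^2).
$$

\emph{Second term.} The commutator $[V,\partial^4]v_y$ is a linear combination of the functions $\partial^k(V^{(4-k)}v_y)$ with $k\le3$. We use $|\psi|\le|y|$ and Lemma \ref{L:weight} with $W=\cosh(y/4)$. The contribution is $O(\delta^{1/4}\|v\|_\loc\|v_y\|_\loc)=O(\tau\|z\|_{H^2}^2)$.

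\emph{Third term.} Since $\Theta Q=Q-\delta\Theta Q''''$, we have $\la\psi v,\Theta Q\ra=\la z,yQ\ra+O(\tau\|z\|)$. By \eqref{param},
$$
a=-\frac2{M_*}\la z',Q^9\ra+O(\tau\|z\|)+O(\|\epsilon\|_\loc^2).
$$
The contribution is therefore
$$
\frac{16}{M_*}\la z,yQ\ra\la z',Q^9\ra+O(\tau\|z\|_{H^2}^2)+O_\delta(\eta\|\epsilon\|_A^2).
$$

\emph{Fourth term.} We have $|\psi|\le B\omega^2$ and $\|\omega\mathcal R\|\lesssim A\eta\|\epsilon\|_A$. By \eqref{vbd}, the contribution is $O_\delta(AB\eta\|\epsilon\|_A^2)$.

Summing the four terms,
$$
\frac d{ds}\int\psi v^2\le-\cB(z)+C\tau\|z\|_{H^2}^2+C_\delta B(A^{-1}+A\eta)\|\epsilon\|_A^2 .
$$
By \eqref{ids} and the orthogonality conditions on $\epsilon$, the function $v$ is orthogonal to $\Theta^{-1}Q$ and $\Theta^{-1}Q'$. Hence $|\la z,Q\ra|+|\la z,Q'\ra|\lesssim\tau\|z\|$. The form $\cB$ is bounded on $H^2$, so Prop.~\ref{P:spec} gives $\cB(z)\ge\frac12c_0\|z\|_{H^2}^2$ for small $\tau$. It remains to fix $\delta$ and $B$ so that $C\tau\le\frac14c_0$.
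\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:virial}]
By Lemma \ref{L:conv}, $\|\epsilon\|_\loc\lesssim\|z\|$. Choose $\mu>0$, independent of $A$ and $\eta$, so that $\mu C_1\|\epsilon\|_\loc^2\le c_2\|z\|^2$. Then take $A$ large, and finally $\eta$ small. Lemmas \ref{L:v1} and \ref{L:v2} give
$$
\frac d{ds}\Big(\int\psi v^2+\mu\int\varphi\epsilon^2\Big)\le-\frac{\mu c_1}2\|\epsilon\|_A^2 .
$$
The quantity in parentheses is bounded, so the proposition follows by integration in $s$.
\end{proof}

\section{Blow-up, completion of part (1) of Theorem \ref{T:main}}\label{S:part1}

Repeat the computation of Lemma \ref{L:v1} with the weight $\sigma^2$. It gives $\big|\frac d{ds}\|\epsilon\|_\loc^2\big|\lesssim\|\epsilon\|_A^2$. By Prop.~\ref{P:virial}, $\|\epsilon\|_\loc^2$ is integrable and has an integrable derivative. Hence $\|\epsilon(s)\|_\loc\to0$. As $\epsilon$ is bounded in $H^2$, it follows that $\epsilon(s)\rightharpoonup0$ in $H^2$.

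Let $E_0=E(u_0)<0$. Expanding the energy and using \eqref{Qeq}, we find
$$
\lambda^4E_0=E(Q+\epsilon)=-\la\epsilon,Q\ra+E(\epsilon)+O(\|\epsilon\|_\loc^2).
$$
By \eqref{GN}, $E(\epsilon)\ge0$. Therefore
\begin{equation}\label{energy}
\lambda^4|E_0|\le\la\epsilon,Q\ra+C\|\epsilon\|_\loc^2\lesssim\|\epsilon\|_\loc .
\end{equation}
Thus $\lambda$ is bounded and tends to $0$. Moreover,
$$
\int_0^T\lambda^3\,dt=\int_0^\infty\lambda^8\,ds\lesssim E_0^{-2}\int_0^\infty\|\epsilon\|_\loc^2\,ds<\infty .
$$
Finally, $(\lambda^5)_t=5a\to0$, so $\lambda^5=o(T-t)$ if $T<\infty$. Since $\|u_{xx}\|\sim\lambda^{-2}$, part (1) is proved. \qed

\section{Decay on the right and the $L^1$-type functional,\\ completion of part (2) of Theorem \ref{T:main}}\label{S:part2}

Assume that $\int_0^\infty x^\nu u_0^2<\infty$ with $\nu>1$. After rescaling the solution we may suppose that $\lambda\le1$. Then
$$
x_t=(1+b)\lambda^{-4}\ge\tfrac12\lambda^{-4}\ge\tfrac12 .
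$$

\begin{lemma}[monotonicity on the right]\label{L:mono}
If $\eta$ is small, then $\displaystyle\sup_{0\le t<T}\int_{x>x(t)}|u(t,x)|\,dx<\infty$.
\end{lemma}

\begin{proof}
Let $\phi(x)=\frac2\pi\arctan(e^{x/K})$. Then $\phi'=\frac1{\pi K}\sech(x/K)$ and $|\phi'''|+|\phi^{(5)}|\lesssim K^{-2}\phi'$. Fix $t_0<T$ and $R\ge0$. For $t\le t_0$ set
$$
\mathcal I(t)=\int\phi\big(x-\tfrac12(x(t)+x(t_0))-R\big)\,u^2\,dx .
$$
We use \eqref{kato}, the bound $x_t\ge\frac12$, and the interpolation inequality $\int\phi'u_x^2\lesssim\int\phi'(u_{xx}^2+u^2)$. For a large absolute constant $K$, they give
$$
\mathcal I'\le-\frac18\int\phi'(u_{xx}^2+u^2)+\frac95\int\phi'u^{10}.
$$

On any interval $J$ of length one, $\phi'$ is comparable to a constant and
$$
\int_Ju^{10}\lesssim\|u\|_{L^2(J)}^8\int_J(u_{xx}^2+u^2).
$$
Suppose that $J$ lies in $\{|x-x(t)|\ge R_0\}$. Since $\lambda\le1$, we have $\|u\|_{L^2(J)}\le\eta+\|Q\|_{L^2(|y|\ge R_0)}$. For $R_0$ large and $\eta$ small, this region is absorbed by the negative term. In the remaining region,
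$$
\phi'\lesssim e^{-R/K}e^{-(x(t_0)-x(t))/2K},\qquad \int u^{10}\lesssim\lambda^{-4}\lesssim x_t .
$$
Integrating in time gives $\mathcal I(t_0)\le\mathcal I(0)+Ce^{-R/K}$. Since $x(t_0)\ge x(0)$, we conclude that
$$
\int_{x>x(t_0)+R}u^2(t_0)\lesssim\int\phi(x-x(0)-R)\,u_0^2+e^{-R/K}\lesssim_{u_0}(1+R)^{-\nu}.
$$
As $\nu>1$, the lemma follows from the Cauchy--Schwarz inequality on dyadic intervals.
\end{proof}

Define
$$
\rho(y)=\int_{-\infty}^y\Lambda Q,\qquad
\mathcal J(t)=\int u(t,x)\,\rho\Big(\frac{x-x(t)}{\lambda(t)}\Big)dx .
$$
The function $\rho$ is bounded and belongs to $L^2(-\infty,0)$. By Lemma \ref{L:mono}, $\mathcal J$ is bounded on $[0,T)$.

To differentiate $\mathcal J$, insert a cutoff $\chi(x/n)$. On compact time intervals its derivatives produce errors that tend to zero as $n\to\infty$. At the two end times we pass to the limit by Lemma \ref{L:mono}. With $U=Q+\epsilon$, the result is
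$$
\frac{d\mathcal J}{ds}=-\lambda^{1/2}\Big(\la U''''+U-U^9,\Lambda Q\ra+b\la U,\Lambda Q\ra+a\la U,y\Lambda Q\ra\Big).
$$
Here $U''''+U-U^9=\cL\epsilon-N$ and $\la Q,\Lambda Q\ra=\la Q,y\Lambda Q\ra=0$. By \eqref{ids}, \eqref{param} and \eqref{energy},
$$
\frac{d\mathcal J}{ds}=\lambda^{1/2}\big(4\la\epsilon,Q\ra+O(\|\epsilon\|_\loc^2)\big)\ge4|E_0|\lambda^{9/2}-C\|\epsilon\|_\loc^2 .
$$
Prop.~\ref{P:virial} now gives $\int_0^\infty\lambda^{9/2}\,ds<\infty$. Since $\lambda\le1$, we obtain $T=\int_0^\infty\lambda^5\,ds<\infty$. \qed

\section{The spectral property, proof of Proposition \ref{P:spec}}\label{S:spec}

The statement is invariant under $Q\mapsto-Q$, so we may take $Q\in\cG$. Set
$$
I=\int Q=\int Q^9>0,\qquad m=1+\xi^4,\qquad g=\frac{\widehat{Q^9}}I,\qquad q=\frac{\hat Q}I=\frac gm,
$$
$$
X=\int_0^\infty q^2\,d\xi=\frac{\pi M_*}{I^2}.
$$
The function $g$ is a multiple of a ninefold convolution of $\hat Q$. It is therefore even and nonincreasing on $[0,\infty)$, with $0\le g\le g(0)=1$.

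\begin{lemma}[a priori bounds on ground states]\label{L:apriori}
The following hold.
\begin{enumerate}
\item $Q^8\le3.46\,x^{-8}$ for all $x\ne0$, and $xV'\le0$ for $x^2\le1.89$.
\item $\int|x|^3V\le11$ and $\int|x|^3(V-1)_+\le5.3$.
\item $X\ge0.7$ and $\int_0^\infty g^2\le\frac{15}4X$.
\item With $\gamma=-g''(0)$, we have $|g'+\gamma\xi g|\le0.12\,\xi^3$ for $\xi\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: global bounds.} We have $E(ke^{-x^2/2})=0$ when $k^8=\frac{15}4\sqrt5$. By \eqref{GN}, $M_*^4\le\frac{15}4\sqrt5\,\pi^2$, so $M_*\le3.017$. By H\"older's inequality and \eqref{ids},
$$
I\le\Big(\int Q^{10}\Big)^{7/8}\Big(\int Q^2\Big)^{1/8}=\big(\tfrac54\big)^{7/8}M_*\le1.2157\,M_* .
$$
Hence $X\ge0.7$ and $I/\pi\le1.1676$. Since $\hat Q$ is monotone on each half-line and $0\le\hat Q\le I/m$,
\begin{equation}\label{ptw}
|xQ(x)|\le\frac1{2\pi}\int|\hat Q'|=\frac I\pi,\qquad |Q(x)|\le Q(0)\le\frac I{2\sqrt2}.
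\end{equation}
The first of these gives $Q^8\le3.46\,x^{-8}$.

\emph{Step 2: the height of $Q$.} Let $\theta=Q(0)^8$, $w=Q/Q(0)$ and $\kappa=-w''(0)$. Evaluate the first integral
$$
Q'Q'''-\tfrac12Q''^2+\tfrac12Q^2-\tfrac1{10}Q^{10}=0
$$
at the origin. This gives $\kappa^2=1-\theta/5$. Since $\hat Q\ge0$, we can write $w(x)=\int\cos(x\xi)\,d\pi_Q(\xi)$ for a probability measure $\pi_Q$. Its second moment is $\kappa$ and its fourth moment is $w''''(0)=\theta-1$.

The function equal to $\cos\sqrt r$ on $[0,\pi^2]$ and to $-1$ on $[\pi^2,\infty)$ is convex and lies below $\cos\sqrt r$. Jensen's inequality thus gives
\begin{equation}\label{cos}
w(x)\ge\cos(\sqrt\kappa\,x)\quad\text{for }\sqrt\kappa\,|x|\le\pi/2 .
\end{equation}
Therefore
$$
3.772\ge\tfrac54M_*=\theta^{5/4}\int w^{10}\ge\frac{63\pi}{256}\,\theta^{5/4}\kappa^{-1/2}.
$$
If $\theta\ge3$, then $\kappa^2\le0.4$ and the right side exceeds $3.83$. So $\theta<3$ and $0.632<\kappa<1$. It follows that $\int Q^{18}\le3\int Q^{10}=\frac{15}4M_*$, and Plancherel's theorem completes (3).

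\emph{Step 3: moments.} By \eqref{cos}, $Q>0$ on $|x|\le\sqrt2$. The Taylor bounds for cosine and sine give
$$
w(x)\le P(x^2),\quad P(r)=1-0.316\,r+\frac{r^2}{12},\qquad
xw'(x)\le-0.632\,x^2+\frac{x^4}3 .
$$
The last bound completes (1).

The function $P^8$ is convex. On $[0,2]$ it therefore lies below the piecewise linear function $\ell$ with the values
$$
\begin{array}{c|ccccc}
r&0&1/2&1&3/2&2\\ \hline
\ell(r)&1&0.308&0.121&0.068&0.059
\end{array}
$$
One computes $\int_0^2\ell\,dr=0.51325$ and $\int_0^2r\ell\,dr\le0.2573$. Let $\bar V=27\,\ell(x^2)$ for $|x|\le\sqrt2$ and $\bar V=31.14\,x^{-8}$ for $|x|>\sqrt2$. Then $V\le\bar V$, and
\begin{equation}\label{mom}
\begin{aligned}
\int_{|x|\le\sqrt2}|x|Q^8&\le1.54, &\qquad \int_{|x|\le\sqrt2}|x|^3Q^8&\le0.772,\\
\int_{|x|>\sqrt2}|x|Q^8&\le0.145, & \int_{|x|>\sqrt2}|x|^3Q^8&\le0.433 .
\end{aligned}
\end{equation}
The same integrals give $\int|x|^3\bar V\le10.85$. Moreover, $\bar V\ge1$ exactly when $x^8\le31.14$. Hence
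$$
\int|x|^3(\bar V-1)_+=\int|x|^3\bar V-\sqrt{31.14}\le5.3,
$$
which proves (2).

\emph{Step 4: proof of (4).} By \eqref{ptw}, \eqref{mom} and the Cauchy--Schwarz inequality,
$$
S:=\frac1I\int x^2|Q|^9\le\frac{\sqrt{1.54\cdot0.772}}{2\sqrt2}+\frac{0.145}\pi\le0.432 .
$$
Thus $0\le\gamma\le S$ and $0\le1-g\le\frac12S\xi^2$. Now write
$$
-\frac{g'}\xi-\gamma g=\gamma(1-g)-\frac1I\int x^2\Big(1-\frac{\sin x\xi}{x\xi}\Big)Q^9\,dx .
$$
The first term on the right lies in $[0,\,0.094\,\xi^2]$. In the second we use $0\le1-\frac{\sin r}r\le\frac{r^2}6$, the bound $|xQ|\le I/\pi$, and the positivity of $Q$ on $|x|\le\sqrt2$. By \eqref{mom}, the normalized integral lies between $-\frac{0.433}{6\pi}\xi^2\ge-0.023\,\xi^2$ and $\frac{1.205}{6\pi}\xi^2\le0.064\,\xi^2$. This proves (4).
\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:spec}]
The form $\cB$ does not couple even and odd functions, so we treat them separately.

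\emph{Even functions.} Let $f$ be even with $f\perp Q$. The rank two term vanishes, and
$$
\cB(f)=\la\cL f,f\ra+4\|f''\|^2-\int xV'f^2 .
$$
The first term is nonnegative by \eqref{Lpos}. Let $x_1^2=1.89$. We have $-xV'\ge0$ on $[-x_1,x_1]$. Outside this interval,
$$
-\int_{x_1}^\infty xV'f^2=x_1V(x_1)f(x_1)^2+\int_{x_1}^\infty V(f^2+2xff')\ge-\int_{x_1}^\infty x^2Vf'^2 .
$$
Since $f'(0)=0$, we have $f'(x)^2\le\frac12|x|\,\|f''\|^2$. By Lemma \ref{L:apriori}(1), $\int_{|x|>x_1}|x|^3V\le31.14/(2x_1^4)\le4.4$. Hence $\cB(f)\ge1.8\,\|f''\|^2$.

On the other hand, the definition of $\cB$ and interpolation give $\cB(f)\ge\frac12\|f\|^2-C\|f''\|^2$. These two bounds together prove coercivity on even functions.

\emph{Odd functions.} Let $f$ be odd with $f\perp Q'$. Then
$$
2xff'\ge-\tfrac12(xf'-f)^2=-\tfrac12\Big(\int_0^xrf''(r)\,dr\Big)^2\ge-\frac{|x|^3}{12}\|f''\|^2 .
$$
By Lemma \ref{L:apriori}(2), $\int2xVff'\ge-\|f''\|^2$. Let $\|f\|_*^2=\|f\|^2+4\|f''\|^2$ and
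$$
h=\tfrac32\,xQ-(Q^9)'+\big(3+\tfrac32\gamma\big)Q' .
$$
Since $f\perp Q'$,
$$
\la f,h\ra^2=\big(\tfrac32\la f,xQ\ra+\la f',Q^9\ra\big)^2\ge6\,\la f,xQ\ra\la f',Q^9\ra .
$$
Therefore
\begin{equation}\label{odd}
\cB(f)\ge\|f\|_*^2-\frac8{3M_*}\la f,h\ra^2 .
\end{equation}

We estimate $h$ on the Fourier side. Using $q=g/m$, we find $\hat h=-iI(H_1+H_2)$, where
$$
H_1=\xi g\,\Gamma,\qquad \Gamma=1+\frac{6\xi^2}{m^2}-\frac3m,\qquad H_2=-\frac32\cdot\frac{g'+\gamma\xi g}m .
$$
Write $[H]^2=\int_0^\infty H^2(1+4\xi^4)^{-1}d\xi$. By the Cauchy--Schwarz inequality and $M_*=I^2X/\pi$,
\begin{equation}\label{dual}
\frac{\la f,h\ra^2}{M_*}\le\frac{([H_1]+[H_2])^2}X\,\|f\|_*^2 .
\end{equation}
Lemma \ref{L:int} below and Lemma \ref{L:apriori}(3) give
$$
[H_1]^2\le0.216\,X+0.025\int_0^\infty g^2\le0.31\,X .
$$
Lemma \ref{L:apriori}(3),(4) and \eqref{K6} give
$$
[H_2]\le0.18\,[\xi^3/m]\le0.0368\le0.044\sqrt X .
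$$
Thus $([H_1]+[H_2])^2\le0.362\,X$. Since $\frac83\cdot0.362<0.97$, \eqref{odd} and \eqref{dual} yield $\cB(f)\ge0.03\,\|f\|_*^2$.

\emph{The kernel.} Elements of $\ker\cL$ decay exponentially, and we may again separate them by parity.

Let $k\in\ker\cL$ be odd. Its primitive is even and decaying. Subtract a multiple of $Q$ from this primitive to get $f\perp Q$ with $\cL f'=0$. By \eqref{kato}, $\cB(f)=-2\la xf,\cL f'\ra=0$. Hence $f=0$, so $k$ is a multiple of $Q'$.

Let $k\in\ker\cL$ be even, and set $f=k-k(0)Q/Q(0)$. Since $\la\cL Q,Q\ra<0$, we have $\la\cL f,f\ra\le0$. Also $f(0)=f'(0)=0$, so $f(x)^2\le\frac16|x|^3\|f''\|^2$. Lemma \ref{L:apriori}(2) then gives
$$
\la\cL f,f\ra\ge\|f''\|^2-\int(V-1)_+f^2\ge\big(1-\tfrac{5.3}6\big)\|f''\|^2 .
$$
Hence $f=0$. So $k$ is a multiple of $Q$, and $k=0$ because $\cL Q\ne0$.
\end{proof}

\section{Appendix}

With $r=\xi^2$, we have $m=1+r^2$ and
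$$
\Gamma=1-3\Big(\frac{1-r}{1+r^2}\Big)^2 .
$$
Set $\Phi=r\Gamma^2/(1+4r^2)$, so that $[H_1]^2=\int_0^\infty g^2\Phi\,d\xi$.

We first evaluate some integrals. For $k=0,2$ let
$$
J_{k,j}=\int_0^\infty\frac{\xi^k}{m^j}\,d\xi,\qquad K_{k,j}=\int_0^\infty\frac{\xi^k}{m^j(1+4\xi^4)}\,d\xi .
$$
Then $J_{0,1}=J_{2,1}=\frac\pi{2\sqrt2}$, $K_{0,0}=\frac\pi4$ and $K_{2,0}=\frac\pi8$. Integration by parts and partial fractions give
$$
J_{k,j+1}=\Big(1-\frac{k+1}{4j}\Big)J_{k,j},\qquad K_{k,j}=\tfrac13\big(4K_{k,j-1}-J_{k,j}\big).
$$
To six decimals,
$$
\begin{array}{c|cccc}
j&1&2&3&4\\ \hline
K_{0,j}&0.676957&0.624930&0.590269&\\
K_{2,j}&0.153359&0.111918&0.091374&0.078444
\end{array}
$$
Using $\xi^4=m-1$, we obtain
\begin{equation}\label{K6}
[\xi^3/m]^2=K_{2,1}-K_{2,2}\le0.204^2
\end{equation}
and
\begin{equation}\label{Phi}
\begin{aligned}
\int_0^\infty\Phi\,d\xi={}&K_{2,0}-6K_{2,1}+9K_{2,2}+36(K_{2,3}-K_{2,4})\\
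&+12(K_{0,1}-K_{0,2})-36(K_{0,2}-K_{0,3})\le0.322 .
\end{aligned}
\end{equation}

\begin{lemma}[an inequality for decreasing functions]\label{L:int}
If $g\in L^2(0,\infty)$ is nonnegative and nonincreasing, then
$$
\int_0^\infty g^2\Phi\,d\xi\le0.216\int_0^\infty\frac{g^2}{m^2}\,d\xi+0.025\int_0^\infty g^2\,d\xi .
$$
\end{lemma}

\begin{proof}
Let $\Psi=\Phi-0.216\,m^{-2}-0.025$. We show that $\Psi\le0$ on $[0,\frac34]$ and that
\begin{equation}\label{goal}
\int_0^{3/4}\Psi\,d\xi+\int_{3/4}^\infty\Psi_+\,d\xi<0 .
\end{equation}
By monotonicity of $g$, the integral $\int g^2\Psi$ is then at most $g(\frac34)^2$ times the left side of \eqref{goal}, which proves the lemma.

Note that $\Gamma$ is increasing for $0\le r\le1$. For $r\ge1$ we have $0.871\le\Gamma\le1$, because $\frac{r-1}{1+r^2}\le\frac{\sqrt2-1}2$.

\emph{The interval $0\le\xi\le\frac34$.} Here $m^2\Gamma=r^4-r^2+6r-2\ge5.6\,r-2$. Where $\Gamma\le0$, this gives
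$$
m^2\Phi\le r(2-5.6\,r)^2\le\frac{32}{27\cdot5.6}<0.216 .
$$
Where $\Gamma\ge0$, we use $\Gamma\le0.669$, $m\le1.317$ and $r/(1+4r^2)\le\frac14$ to get $m^2\Phi\le0.195$. So $\Psi\le0$ on this interval.

\emph{The half-line $\xi\ge\sqrt{10}$.} Here $\Phi\le1/(4r)\le0.025$, so $\Psi\le0$. Also $\Gamma\ge0.976$, which gives $\Phi\ge0.95/(4r)$ and $\int_{\sqrt{10}}^\infty\Phi\,d\xi\ge0.075$. Since $\int_0^{\sqrt{10}}m^{-2}d\xi\ge0.832$, \eqref{Phi} yields
$$
\int_0^{\sqrt{10}}\Psi\,d\xi\le0.322-0.075-0.216\cdot0.832-0.025\sqrt{10}\le-0.011 .
$$

\emph{The negative part of $\Psi$ on $[\frac34,\sqrt{10}]$.} On $[0.75,0.8]$ we have $\Gamma\ge0.668$, $r/(1+4r^2)\ge0.242$ and $m^2\ge1.732$. Hence $\Psi\ge-0.042$ there. On $[0.8,1]$ we have $\Gamma\ge0.804$, $r/(1+4r^2)\ge0.2$ and $m^2\ge1.986$. Hence $\Psi\ge-0.005$ there.

For $r\ge1$, the bounds $\frac r{1+4r^2}\ge\frac1{4r}-\frac1{16r^3}$ and $m^2\ge3r^3$ give
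$$
\Psi\ge\frac{0.189}r-\frac{0.12}{r^3}-0.025 .
$$
The right side is concave in $1/r$. It is positive at $r=1$ and $r=7$, hence for $1\le r\le7$. It is at least $-0.0065$ for $7\le r\le10$. Altogether,
$$
\int_{3/4}^{\sqrt{10}}\Psi_-\,d\xi\le0.042\cdot0.05+0.005\cdot0.2+0.0065\,(\sqrt{10}-\sqrt7)\le0.007 .
$$

The left side of \eqref{goal} equals $\int_0^{\sqrt{10}}\Psi\,d\xi+\int_{3/4}^{\sqrt{10}}\Psi_-\,d\xi$, which is at most $-0.004$.
\end{proof}

\end{document}
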